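\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout
\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\cy}[1]{\bZ/{#1}}
\newcommand{\ZG}{\bZ G}
\newcommand{\QG}{\bQ G}
\newcommand{\Zp}{\bZ_{(p)}}
\newcommand{\wG}{\widetilde G}
\newcommand{\wM}{\widetilde M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gtwo}{{\mathfrak G}_2}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\wh}{Wh}
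\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}
\title[Free Actions of Odd Order Groups]
{Free Actions of Odd Order Groups on $S^n\times S^n$: the Exact Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite group $G$ of odd order we determine all $n$ such that $G$ acts freely and smoothly on $S^n\times S^n$. If $G\neq 1$, an action exists exactly when $G$ has rank at most two and $n+1$ is a multiple of an explicit integer $2d(G)$. In particular, for every odd prime $p$, the extraspecial group $G_p$ of order $p^3$ and exponent $p$ acts if and only if $n=2pr-1$ for some $r\geq 1$. In all these dimensions we also obtain free actions of a one-dimensional Lie group containing $G_p$.
\end{abstract}
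\maketitle

\section*{Introduction}

By theorems of Conner \cite{conner} and Heller \cite{heller}, a finite group $G$ which acts freely on a product of two spheres has no subgroup $(\cy p)^3$; that is, $\rank G\leq 2$. For actions on $S^n\times S^n$ the value of $n$ also matters. Lewis \cite{lewis} showed that a non-abelian $p$-group, $p$ odd, can act freely only if $n=2pr-1$ for some $r\geq 1$.

The basic test case is the extraspecial group $G_p$ of order $p^3$ and exponent $p$. Hambleton and \"Unl\"u \cite{hu0} constructed a free smooth $G_p$-action on $S^{2p-1}\times S^{2p-1}$ for regular primes $p$. In \cite{hu2} they extended this to all odd primes and all finite subgroups of the Lie group $\wG_p=(S^1\times G_p)/(\cy p)$, the central product of $G_p$ with a circle. They also found a free action of $\wG_3$ on $S^5\times S^5$, and free actions on $S^{11}\times S^{11}$ of the odd order subgroups of the exceptional Lie group $\Gtwo$ (see \cite{hu0}, \cite{hu1}). For $G_p$ this covers $r=1$ and $(p,r)=(3,2)$, and the remaining dimensions were left open. Other constructions give actions of products of two periodic groups on some $S^n\times S^n$ \cite{h}, and of rank two $p$-groups on products of spheres of different dimensions \cite{adu}.

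In this paper we solve the existence problem for all groups of odd order, in all dimensions. For a $p$-group $P$, let $a(P)$ be the least index of an abelian subgroup. For a finite group $G$, define $d(G)$ to be the least common multiple of
\begin{itemize}
\item the numbers $a(P)$, for the Sylow subgroups $P\subseteq G$, and
\item the exponents of the groups $N_G(E)/C_G(E)$, for the elementary abelian subgroups $E\subseteq G$.
\end{itemize}
If $G\neq 1$ has odd order and rank one, then $2d(G)$ is its cohomological period. We say that classes $\theta_1,\theta_2\in H^{n+1}(G;\bZ)$ form a \emph{system of parameters} if, for each prime $p$, the ring $H^*(G;\bF_p)$ is a finitely generated module over the subring generated by their reductions.

\begin{thma}
Let $G$ be a non-trivial finite group of odd order, and let $n\geq 1$. The following are equivalent.
\begin{enumerate}
\item $G$ acts freely and smoothly on $S^n\times S^n$.
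\item There is a finite-dimensional free $G$-CW complex $X\simeq S^n\times S^n$.
\item $n$ is odd, and $H^{n+1}(G;\bZ)$ contains a system of parameters $\theta_1,\theta_2$.
\item $\rank G\leq 2$, and $2d(G)$ divides $n+1$.
\end{enumerate}
\end{thma}

Here $S^n\times S^n$ always has its standard smooth structure. Condition (3) is the one under which Benson and Carlson \cite{bc} construct a finite projective chain complex with the homology of $S^n\times S^n$. Thus for groups of odd order, whenever their algebraic model exists, there is a smooth action in the same dimension. We single out two special cases.

\begin{thmb}
Let $p$ be an odd prime.
\begin{enumerate}
\item $G_p$ acts freely and smoothly on $S^n\times S^n$ if and only if $n=2pr-1$ for some $r\geq 1$. If $p\geq 5$, the same is true of every non-metacyclic $p$-group of rank two.
\item Every finite odd order subgroup of $\Gtwo$ acts freely and smoothly on $S^{6r-1}\times S^{6r-1}$, for all $r\geq 1$.
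\end{enumerate}
\end{thmb}

It was conjectured in \cite{hu2} that, for $p\geq 5$, a rank two $p$-group acting freely and smoothly on some $S^{2pr-1}\times S^{2pr-1}$ is either metacyclic or a subgroup of $\wG_p$. By Theorem B, the groups $B(k,\epsilon)$ of Section \ref{sec:sylow} are counterexamples for every $p\geq 5$ and every $r$.

For $p$-groups our construction uses no surgery, and it also applies to the Lie groups $\wG_p$.

\begin{thmc}
For every odd prime $p$ and all $r,s\geq 1$, the group $\wG_p$ acts freely and smoothly on $S^{2pr-1}\times S^{2ps-1}$.
\end{thmc}

We do not treat groups of even order, and the criterion of Theorem A fails for them. The alternating group $A_4$ satisfies (3) for suitable $n$, but by Oliver \cite{oliver} it acts freely on no $S^n\times S^n$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{A chain complex of Benson and Carlson}\label{sec:bc}

Throughout the paper $G$ is a non-trivial finite group of odd order. Chain complexes are regarded as objects of the derived category. A complex is \emph{perfect} if it is equivalent to a bounded complex of finitely generated projective modules.

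Let $n=2m-1$ and $\theta\in H^{2m}(G;\bZ)=\Ext^{n+1}_{\ZG}(\bZ,\bZ)$. We write $C(\theta)$ for a bounded complex of $\ZG$-lattices with homology $\bZ$ in degrees $0$ and $n$, no other homology, and $k$-invariant $\theta$. If $E\subseteq G$ is an elementary abelian $p$-group, then $H^*(E;\bF_p)$ modulo nilpotent elements is the polynomial ring on $E^*=\Hom(E,\bF_p)$, with $E^*$ in degree two. The restriction of $\theta$ therefore gives a form $\theta^E$ of degree $m$ on $E\otimes\overline\bF_p$, which is invariant under $N_G(E)$.

\begin{lemma}\label{variety}
For $\theta_1,\dots,\theta_k\in H^{2m}(G;\bZ)$ and a prime $p$, the following are equivalent.
\begin{enumerate}
\item $H^*(G;\bF_p)$ is a finitely generated module over $\bF_p[\theta_1,\dots,\theta_k]$.
\item For each elementary abelian $p$-subgroup $E$, the forms $\theta_i^E$ have no common zero other than $0$.
\item $C(\theta_1)\otimes\dots\otimes C(\theta_k)\otimes\Zp$ is perfect over $\Zp G$.
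\end{enumerate}
\end{lemma}

\begin{proof}
This is the standard theory of varieties (see \cite{bc}, \cite[Chap.~5]{benson}). Condition (1) says that the zero sets of the $\theta_i$ in the variety of $G$ meet only in $0$. By Quillen's stratification theorem this is equivalent to (2). The support variety of $C(\theta)\otimes\overline\bF_p$ is the zero set of $\theta$, the variety of a tensor product is the intersection of the varieties, and a complex is perfect exactly when its variety is $0$. Finally, a bounded complex of $\Zp G$-lattices is perfect if and only if its reduction mod $p$ is perfect.
\end{proof}

In particular, $\theta_1,\theta_2$ is a system of parameters if and only if $C(\theta_1)\otimes C(\theta_2)$ is perfect over $\ZG$. The following comparison map is also used in \cite{hu0}.

\begin{lemma}\label{compare}
Let $X$ be an $(n-1)$-connected free $G$-CW complex, and let $z_1,z_2\in H^n(X;\bZ)^G$ have transgressions $\theta_1,\theta_2\in H^{n+1}(G;\bZ)$. There is a morphism
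$$\psi\colon C_*(X)\to C(\theta_1)\otimes C(\theta_2)$$
which induces an isomorphism on $H_0$ and, up to signs, the map $(z_1,z_2)$ on $H_n$ and the map $z_1\cup z_2$ on $H_{2n}$.
\end{lemma}

\begin{proof}
Truncate $C_*(X)$ above degree $n$, and push out along $z_i\colon H_n(X)\to\bZ$. This gives $\psi_i\colon C_*(X)\to C(\theta_i)$. Compose $\psi_1\otimes\psi_2$ with the Alexander--Whitney diagonal.
\end{proof}

\begin{proposition}\label{necessary}
Let $X\simeq S^n\times S^n$ be a finite-dimensional free $G$-CW complex, for some $n\geq 1$. Then $n$ is odd, $G$ acts trivially on $H_*(X)$, and any basis of $H^n(X;\bZ)$ transgresses to a system of parameters.
\end{proposition}

\begin{proof}
The complex $C_*(X)$ is perfect, and finitely generated projective $\ZG$-modules are rationally free \cite{swan}. So each $g\neq 1$ has Lefschetz number zero. Since $g$ has odd order, it acts trivially on $H_{2n}(X)$, and on $H_n(X)=\bZ^2$ it acts either trivially or with trace $-1$. Hence $n$ is odd and $g$ acts trivially. The map $\psi$ is now an equivalence, and Lemma \ref{variety} applies.
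\end{proof}

\section{An overview of the proof}

In Theorem A, the implication (1) $\Rightarrow$ (2) is clear, and (2) $\Rightarrow$ (3) is Proposition \ref{necessary}. We prove (3) $\Rightarrow$ (4) in Proposition \ref{lower}. Assuming (4), with $n=2m-1$, we construct an action in four steps.

\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For each Sylow subgroup $P$ we find representations $V$ and $W$ of $G$, of dimensions $m$ and $m+s$. Each non-trivial isotropy group of $P$ on $S(V)$ fixes an $s$-dimensional subspace of $W$, and acts freely on the unit sphere of the complement.
\item We split a $P$-equivariantly trivial bundle of rank $s$ off $S(V)\times W$. The sphere bundle of the complement is $S^n\times S^n$, with a free $P$-action.
\item The Chern classes $c_m(V)$ and $c_m(W)$, for the various primes, determine a space $B_G$ with a bundle $\nu_G$. An integer combination of the orbit manifolds from (ii) gives an element of $\Omega_{2n}(B_G,\nu_G)$.
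\item We show that this element is represented by a manifold with fundamental group $G$ and universal covering $S^n\times S^n$.
\end{enumerate}

The idea of removing rank one isotropy by means of a sphere bundle comes from Adem and Smith \cite{as} and Adem, Davis and \"Unl\"u \cite{adu}. The $\wG_3$-action in \cite{hu0} is also on a sphere bundle, obtained there by explicit gluing. The framework for Steps (iii) and (iv) is the application of Kreck's modified surgery \cite{kreck} given in \cite{hu0} and \cite{hu2}. We depart from it in two ways. The models of Step (ii) replace the computation of bordism groups. In addition, the finiteness and torsion obstructions cancel over the cells of $S(V)$, much as in the classical product formulas, so no information about class groups is needed.

\section{Representations and cohomology of the Sylow subgroups}\label{sec:sylow}

\subsection{The $p$-groups of rank two}
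Let $p$ be odd. By Blackburn's classification (\cite{blackburn}, see also \cite[Appendix A]{drv}), a $p$-group of rank two is one of the following:
\begin{itemize}
\item a metacyclic group;
\item for $k\geq 3$, the group
$$P(k)=\la a,b,c\mid a^p=b^p=c^{p^{k-2}}=[a,c]=[b,c]=1,\ [a,b]=c^{p^{k-3}}\ra;$$
\item for $k\geq 4$ and $\epsilon$ prime to $p$, the group
$$B(k,\epsilon)=\la a,b,c\mid a^p=b^p=c^{p^{k-2}}=[b,c]=1,\ [a,c]=b,\ [a,b]=c^{\epsilon p^{k-3}}\ra;$$
\item a $3$-group of maximal class and order at least $81$.
\end{itemize}
Note that $G_p=P(3)$. The groups in the last three families have cyclic centre. For any $p$-group $P$, we write $P'$ for the commutator subgroup and $\Omega_1(P)$ for the subgroup generated by the elements of order $p$.

\begin{lemma}\label{structure}
Let $P$ have rank two and cyclic centre, and put $Z=\Omega_1(Z(P))$.
\begin{enumerate}
\item $P$ has a normal subgroup $E\cong(\cy p)^2$ containing $Z$. Its centralizer $P_0$ is metacyclic of index $p$, with $\Omega_1(P_0)=E$. If $P_0'\neq 1$ then $Z\subseteq P_0'$.
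\item If $P$ is not one of the $P(k)$, we can take $E$ to be characteristic. There is then a cyclic characteristic subgroup $J$ of $P$, with $ZP_0'\subseteq J\subseteq P_0$, which contains $C_{P_0}(g)$ for every $g\in P\smallsetminus P_0$ of order $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-cyclic $p$-group of odd order has a normal subgroup $E\cong(\cy p)^2$ \cite[III.7.5]{huppert}. Every non-trivial normal subgroup of $P$ contains $Z$. Since $E$ is not central, $P_0$ has index $p$, and $\Omega_1(P_0)=E$ by the rank condition. The centre of $P_0$ is not cyclic, so $P_0$ is metacyclic by the classification. This proves (1), and shows that $ZP_0'$ is cyclic.

If $P$ is metacyclic then $E=\Omega_1(P)$, so there are no elements $g$ to consider, and we put $J=ZP_0'$. If $P=B(k,\epsilon)$, take $E=P'=\la b,c^{p^{k-3}}\ra$. Then $P_0=\la b,c\ra$ is abelian, so $C_{P_0}(g)=Z(P)$, and we put $J=Z(P)$. If $P$ is a $3$-group of maximal class, then $E$ is its unique normal subgroup of order $9$, and every element outside $C_P(E)$ has centralizer of order $9$ \cite[III.14.6, III.14.13]{huppert}. So $C_{P_0}(g)=Z$, and we put $J=ZP_0'$.
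\end{proof}

\subsection{The degree of a system of parameters}
We need one fact about the integral cohomology of metacyclic groups. Its proof uses transfers of Chern classes as generators (compare Huebschmann \cite{huebschmann}).

\begin{lemma}\label{metacyclic}
Let $Q$ be a $p$-group, $p$ odd, with a cyclic normal subgroup $T$ such that $Q/T$ is cyclic. Put $A=C_Q(T)$ and $q=[Q:A]$. Suppose that $E\cong(\cy p)^2$ is central in $Q$, and let $x,y$ be a basis of $E^*$ with $y$ vanishing on $E\cap T$. Then $\theta^E\in\bF_p[x^q,y]$ for every $\theta\in H^{2m}(Q;\bZ)$.
\end{lemma}

\begin{proof}
The group $A$ is abelian and contains $E$. Choose a character $\lambda$ of $A$ which is faithful on $T$, and put $u=c_1(\lambda|_T)$. A generator of $Q/T$ multiplies $u$ by an integer $\rho\equiv 1\pmod p$, whose multiplicative order modulo $|T|$ is $q$.

For $i\geq 1$ put $q_i=\gcd(i,q)$ and $t_i=q/q_i$. Then $\rho^i$ has order $t_i$ modulo $|T|$, so $H^{2i}(T;\bZ)^Q$ is generated by $t_iu^i$. Let $A_i\supseteq A$ be the subgroup with $[A_i:A]=q_i$, and define
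$$\kappa_i=\tr_{A_i}^Q\Big(c_{q_i}\big(\Ind_A^{A_i}\lambda\big)^{i/q_i}\Big)\in H^{2i}(Q;\bZ),\qquad \kappa_0=1.$$
By the double coset formula, $\kappa_i|_T$ is a unit multiple of $(1+\rho^i+\dots+\rho^{i(t_i-1)})u^i$. Since $p$ is odd, this coefficient is $t_i$ times a unit. Thus $\kappa_i|_T$ generates $H^{2i}(T;\bZ)^Q$.

Let $\eta$ generate $H^2(Q/T;\bZ)$. In the spectral sequence of the extension, the terms of even total degree which can be non-zero are $H^{2j}(Q/T;H^{2i}(T;\bZ))$, and these are generated by the classes $\eta^j\cdot\kappa_i|_T$. Hence the products $\eta^j\kappa_i$ span the even cohomology of $Q$.

The form $\eta^E$ is a multiple of $y$. Since $E$ is central, $\kappa_i|_E=t_i\,c_1(\lambda|_E)^i$. This is zero if $t_i>1$. If $t_i=1$ then $q$ divides $i$, so $\kappa_i^E\in\bF_p[x^q,y^q]$.
\end{proof}

\begin{proposition}\label{lower}
If $\theta_1,\theta_2\in H^{2m}(G;\bZ)$ is a system of parameters, then $\rank G\leq 2$ and $d(G)$ divides $m$.
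\end{proposition}

\begin{proof}
We use condition (2) of Lemma \ref{variety}. Two forms in three variables have a non-trivial common zero, so $\rank G\leq 2$. Let $P$ be a non-trivial Sylow $p$-subgroup. We show that it has an abelian subgroup of index dividing $m$.

Suppose that $P$ is metacyclic, with $T\neq 1$ cyclic normal and $P/T$ cyclic. One of the $\theta_i$ restricts non-trivially to $\Omega_1(T)$, and so restricts to a $P$-invariant generator of $H^{2m}(T;\bZ)$. Therefore $m$-th powers centralize $T$, and the abelian subgroup $C_P(T)$ has index dividing $m$.

Otherwise let $Z\subset E\subseteq P_0$ be as in Lemma \ref{structure}. Choose a basis $x,y$ of $E^*$ such that $y$ vanishes on $Z$ and some element of $P$ acts by $x\mapsto x+y$, $y\mapsto y$. One of the two forms $\theta_i^E$, call it $f$, is non-zero on $Z$, so it contains the monomial $x^m$. Define $T$, $A$ and $q$ for $Q=P_0$ as in Lemma \ref{metacyclic}. If $q>1$ then $Z\subseteq P_0'\subseteq T$, and the lemma gives $f\in\bF_p[x^q,y]$. For $q=1$ this holds trivially.

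Write $f(x,1)=F(x^q)$, where $F$ has degree $m/q$. Invariance of $f$ gives $F(X+1)=F(X)$. Comparing the coefficients in degree $m/q-1$, we see that $p$ divides $m/q$. So $[P:A]=pq$ divides $m$.

Finally, let $E$ be any elementary abelian $p$-subgroup and $\alpha\in N_G(E)/C_G(E)$. Let $v\in E\otimes\overline\bF_p$ be an eigenvector of $\alpha$, with eigenvalue $\zeta$. For some $i$ we have
$$0\neq\theta_i^E(v)=\theta_i^E(\alpha v)=\zeta^m\theta_i^E(v),$$
so $\zeta^m=1$. If $\alpha$ is not semisimple, its unipotent part has order $p$. In that case $P$ is non-abelian, and so $p$ divides $m$. Hence $\alpha^m=1$ in both cases.
\end{proof}

\subsection{Admissible pairs of representations}
All representations are unitary, and their dimensions are complex dimensions.

\begin{definition}\label{admissible}
Let $\Gamma$ be a finite $p$-group or the group $\wG_p$. Let $V$ and $W$ be representations of $\Gamma$ of dimensions $k$ and $l+s$, with $s\geq 0$. The pair $(V,W)$ is \emph{admissible of type $(k,l)$} if
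\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item every isotropy group of the unit sphere $S(V)$ is a finite cyclic $p$-group;
\item for each subgroup $C$ of order $p$ with $V^C\neq 0$, the space $W^C$ has dimension $s$, and $N_\Gamma(C)$ acts trivially on it.
\end{enumerate}
\end{definition}

\begin{lemma}\label{invariant}
Let a group $\Pi$ of order prime to $p$ act on a $p$-group $R$. Let $\lambda$ be a linear character of a $\Pi$-invariant central subgroup $Y$, whose $\Pi$-orbit has length $\ell$. If $\ell$ and $a(R)$ both divide $k$, then $R$ has a representation of dimension $k$, with $\Pi$-invariant character, whose restriction to $Y$ is a sum of $\Pi$-conjugates of $\lambda$.
\end{lemma}

\begin{proof}
By coprimality, the stabilizer $\Pi_\lambda$ fixes some irreducible character $\chi$ of $R$ lying over $\lambda$ \cite[Theorem 13.28]{isaacs}. Its degree is a power of $p$ and is at most $a(R)$, so $\ell\chi(1)$ divides $k$. Take a multiple of the sum of the $\ell$ conjugates of $\chi$.
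\end{proof}

\begin{proposition}\label{pairs}
Suppose that $\rank G\leq 2$ and that $d(G)$ divides $m$. For each Sylow subgroup $P\neq 1$ there are representations $V$ and $W$ of $G$ whose restrictions to $P$ form an admissible pair of type $(m,m)$.
\end{proposition}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup. The group $G$ is solvable by the Feit--Thompson theorem. Since it has odd order and $p$-rank at most two, $G/O_{p',p}(G)$ is abelian of order prime to $p$ \cite[Theorem 4.18]{bg}. Therefore
$$G/O_{p'}(G)\cong P\rtimes\Pi,$$
where $\Pi$ is abelian of odd order prime to $p$. By the Frattini argument, an element of $\Pi$ which normalizes a subgroup $E\subseteq P$ lifts to $N_G(E)$. So the hypothesis gives:
\begin{itemize}
\item[$(*)$] if $\pi\in\Pi$ normalizes an elementary abelian subgroup $E\subseteq P$, then $\pi^m$ centralizes $E$.
\end{itemize}

An irreducible character of the normal Sylow subgroup $P$ extends to its inertia group in $P\rtimes\Pi$ \cite[Corollary 8.16]{isaacs}. Inducing such extensions shows that every representation of $P$ with $\Pi$-invariant character extends to $G$. It is therefore enough to find an admissible pair of $\Pi$-invariant representations of $P$.

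\medskip\noindent
Case (i): \emph{$Z(P)$ is not cyclic.} Then $E=\Omega_1(Z(P))\cong(\cy p)^2$ contains all elements of order $p$. We claim that there are non-trivial characters $\lambda_1,\lambda_2$ of $E$ whose orbits have lengths dividing $m$, and whose kernels lie in different $\Pi$-orbits. If $\Pi$ acts reducibly on $E$, choose them in two distinct invariant lines of the character group, and use $(*)$. If $\Pi$ acts irreducibly, its image in $GL(E)$ is cyclic by Schur's lemma, and has order dividing $m$ by $(*)$. Its orbits on the $p+1$ subgroups of order $p$ have odd length, so there are at least two of them. This proves the claim.

Lemma \ref{invariant}, applied to $\lambda_1$ and $\lambda_2$, gives $V$ and $W$ of dimension $m$. We have $V^E=0$, so the isotropy groups of $S(V)$ have rank at most one and are cyclic. No subgroup of order $p$ has non-zero fixed vectors in both $V$ and $W$. So the pair is admissible, with $s=0$.

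\medskip
In the other cases $Z=\Omega_1(Z(P))$ has order $p$. By $(*)$ and Lemma \ref{invariant} there is an invariant $V$ of dimension $m$ with $V^Z=0$. An isotropy group $H$ of $S(V)$ meets $Z$ trivially. Since $H\times Z$ has rank at most two, $H$ is cyclic. It remains to find $W$ satisfying condition (b) for all subgroups $C\neq Z$ of order $p$. Note that $N_P(C)=C_P(C)$.

\medskip\noindent
Case (ii): \emph{$P$ is cyclic.} There are no such subgroups $C$, and we take $W=V$.

\medskip
From now on $P$ is non-abelian, so $p$ divides $m$. Put $s=m/p$. Any common divisor of $m$ and $p-1$ divides $s$.

\medskip\noindent
Case (iii): \emph{$P=P(k)$.} Let $L$ be a line in $Q=P/Z(P)\cong(\cy p)^2$. Its preimage $P_L$ is isomorphic to $Z(P)\times\cy p$, and $\Omega_1(P_L)/Z\cong L$. By $(*)$, the $m$-th powers in the stabilizer $\Pi_L$ act trivially on $Z$ and on $L$. The commutator pairing $L\times Q/L\to Z$ shows that they also act trivially on $Q/L$. Hence there is a $\Pi_L$-invariant sum $W_L$ of $s$ non-trivial characters of $Q/L$.

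Choose $W_L$ for one line in each $\Pi$-orbit, and transport it to the other lines. Then $W=\bigoplus_L W_L$ is invariant, of dimension $(p+1)s=m+s$. A subgroup $C\neq Z$ of order $p$ maps onto a line $L$. We have $W^C=W_L$, and $C_P(C)=P_L$ acts trivially on this space.

\medskip\noindent
Case (iv): \emph{the remaining groups.} Take $E$, $P_0$ and $J$ from Lemma \ref{structure}(2). Then $P_0/J$ is abelian, and $EJ/J\cong E/Z$ because $J$ is cyclic. By $(*)$, the $m$-th powers in $\Pi$ act trivially on $E$. The commutator pairing $P/P_0\times E/Z\to Z$ shows that they act trivially on $P/P_0$ too. Lemma \ref{invariant} now provides two invariant representations of dimension $s$: a representation $U$ of $P_0/J$ with $U^E=0$, and a representation $\Phi$ of $P/P_0$ with $\Phi^P=0$. Define
$$W=\Ind_{P_0}^P U\oplus\Phi.$$
This is invariant, of dimension $m+s$, and $J$ acts trivially on it.

Let $C\neq Z$ have order $p$. If $C\subseteq P_0$ then $E=CZ$, so $C$ fixes no non-zero vector in the induced representation. Thus $W^C=\Phi$, on which $C_P(C)=P_0$ acts trivially. If $C\not\subseteq P_0$, then $\Phi^C=0$, and the induced representation restricts to $s$ copies of the regular representation of $C$. So $\dim W^C=s$. The group $C_P(C)=C\times C_{P_0}(C)$ is contained in $CJ$, and therefore acts trivially on $W^C$.
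\end{proof}

\section{Free actions of the Sylow subgroups}\label{sec:models}

Let $\St_s(W)$ denote the Stiefel manifold of orthonormal $s$-frames in $W$. If $\dim W=l+s$, then $\St_s(W)\cong U(l+s)/U(l)$ is $2l$-connected.

\begin{theorem}\label{model}
Let $(V,W)$ be an admissible pair of type $(k,l)$ for $\Gamma$, with $k\leq l$. There is a smooth $\Gamma$-vector bundle $\xi$ over $S(V)$ such that
\begin{enumerate}
\item $\xi\oplus\bC^s\cong S(V)\times W$ equivariantly, with trivial action on $\bC^s$;
\item $\Gamma$ acts freely on the sphere bundle $S(\xi)$;
\item $S(\xi)$ is diffeomorphic to $S^{2k-1}\times S^{2l-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct an equivariant map $\sigma\colon S(V)\to\St_s(W)$. The group $\Gamma$ has finitely many subgroups $C$ of order $p$, and each non-trivial isotropy group contains exactly one of them. So the singular set of $S(V)$ is the disjoint union
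$$\coprod_{(C)}\Gamma\times_{N_\Gamma(C)}S(V^C)$$
over the conjugacy classes of those $C$ with $V^C\neq 0$. For one $C$ in each class, let $\sigma$ be constant on $S(V^C)$, with value an orthonormal basis of $W^C$. By condition (b) this is an $s$-frame fixed by $N_\Gamma(C)$. Translation by $\Gamma$ defines $\sigma$ on the singular set.

The sphere $S(V)$ is obtained from its singular set by attaching free cells $\Gamma\times D^j$, with $j\leq 2k-1$. Since $\St_s(W)$ is $2l$-connected, $\sigma$ extends over these cells. By equivariant approximation we may take $\sigma$ to be smooth. Let $\xi_v\subseteq W$ be the orthogonal complement of the frame $\sigma(v)$. Then (1) holds.

Suppose that $(v,w)\in S(\xi)$ has non-trivial isotropy. Then it is fixed by some $C$ of order $p$. By equivariance the $s$ vectors of $\sigma(v)$ lie in $W^C$, so they form a basis of $W^C$. But $w$ is a unit vector in $W^C$ orthogonal to all of them. This contradiction proves (2).

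If we forget the action, $\sigma$ is null-homotopic. So $\xi$ is trivial as a vector bundle, which gives (3).
\end{proof}

Together with Proposition \ref{pairs}, this already proves (4) $\Rightarrow$ (1) in Theorem A for $p$-groups. For the general case we need the $k$-invariants of these actions.

\begin{lemma}\label{kinv}
Suppose that $\Gamma$ is finite and $k=l=m$. Then $H^{2m-1}(S(\xi);\bZ)$ has an invariant basis $z_1,z_2$ with transgressions $c_m(V)$ and $c_m(W)$, and $z_1$ extends over the disk bundle $D(\xi)$.
\end{lemma}

\begin{proof}
Consider the equivariant map
$$S(\xi)\to S(V)\times\St_{s+1}(W),\qquad (v,w)\mapsto\big(v,(\sigma(v),w)\big).$$
The manifold $\St_{s+1}(W)$ is $(2m-2)$-connected, and its homology in degree $2m-1$ is infinite cyclic, generated by the image of a fibre of $S(\xi)$. So the map induces an isomorphism on $H^{2m-1}$. By the obstruction-theoretic definition of Chern classes, suitable generators for the two factors transgress to $c_m(V)$ and $c_m(W)$. The first class is pulled back from $S(V)$, so it extends over $D(\xi)$.
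\end{proof}

\section{The associated space $B_G$ and the bundle data}\label{sec:data}

In Sections \ref{sec:data}--\ref{sec:surgery} we assume that $\rank G\leq 2$ and $n=2m-1\geq 3$, with $d(G)$ dividing $m$. For each prime $p$ dividing $|G|$, fix a Sylow subgroup $P_p$ and representations $V_p$, $W_p$ of $G$ as in Proposition \ref{pairs}. Let $X_p=S(\xi_p)$ be the free $P_p$-manifold given by Theorem \ref{model}.

\subsection{The space $B_G$}
Let $\theta_1,\theta_2\in H^{2m}(G;\bZ)$ be the classes whose $p$-primary components are those of $c_m(V_p)$ and $c_m(W_p)$ respectively, for each $p$. By Lemma \ref{kinv}, their restrictions to $P_p$ are the transgressions of a basis of $H^n(X_p;\bZ)$. By Proposition \ref{necessary} and Lemma \ref{variety}(2), they form a system of parameters for $G$.

Define $B_G$ to be the homotopy fibre of
$$(\theta_1,\theta_2)\colon BG\to K(\bZ\oplus\bZ,n+1).$$
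Its universal covering is $K(\bZ\oplus\bZ,n)$. We denote the two fundamental classes of this covering, and all their pullbacks, by $z_1$ and $z_2$. They are $G$-invariant and transgress to $\theta_1$ and $\theta_2$.

\subsection{The bundle $\nu_G$}
Let $P$ be a $p$-group, and let $I$ be the augmentation ideal of its representation ring. Each quotient $I/I^j$ is a finite $p$-group, and some $I^j$ maps to zero in the $K$-theory of a given finite skeleton of $BP$ (see \cite{atiyah}). We can therefore choose $t$ so that, for each $p$ dividing $|G|$, the sum of $p^t$ copies of any representation of $P_p$ gives a stably trivial bundle over the finite skeleton $BP_p^{(2n+1)}$.

Choose positive integers $e_p$ with $e_p\equiv-1\pmod{p^t}$, and $e_p\equiv 0\pmod{q^t}$ for the other primes $q$ dividing $|G|$. Let $\nu_G$ be the pullback to $B_G$ of the bundle over $BG$ associated to the representation
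$$R=\bigoplus_p\,(V_p\oplus W_p)^{\oplus e_p}.$$
By construction, $V_p\oplus W_p\oplus R$ gives a stably trivial bundle over $BP_p^{(2n+1)}$.

\section{The construction of the bordism element}

An element of $\Omega_{2n}(B_G,\nu_G)$ is represented by a closed smooth $2n$-manifold $M$, a map $f\colon M\to B_G$, and a stable trivialization of $TM\oplus f^*\nu_G$. Let $\wM\to M$ be the induced $G$-covering. The pullback of $\nu_G$ to $\wM$ is canonically $\wM\times R$, so $\wM$ is stably framed. The same holds for bordisms.

\begin{proposition}\label{element}
There is an element of $\Omega_{2n}(B_G,\nu_G)$ such that every representative $(M,f)$ has the following properties.
\begin{enumerate}
\item $\la z_1\cup z_2,[\wM]\ra=1$.
\item $\wM$ bounds a stably framed manifold over which $z_1$ extends.
\end{enumerate}
\end{proposition}

\begin{proof}
The number in (1) is an additive bordism invariant, and the classes satisfying (2) form a subgroup.

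Fix $p$, and write $P=P_p$ and $M_p=X_p/P$. By Lemma \ref{kinv}, the $n$-th Postnikov stage of $M_p$ is the covering of $B_G$ corresponding to $P$. We obtain a map $f_p\colon M_p\to B_G$ under which $z_1,z_2$ pull back to the basis of $H^n(X_p;\bZ)$ given in that lemma. We may assume that the classifying map of $X_p\to M_p$ takes values in $BP^{(2n+1)}$.

By Theorem \ref{model}(1), the tangent bundle of $D(\xi_p)$ is stably $P$-isomorphic to the product bundle with fibre $V_p\oplus W_p$. So $TM_p\oplus f_p^*\nu_G$ is stably the bundle associated to $V_p\oplus W_p\oplus R$. We trivialize it by pulling back a trivialization over $BP^{(2n+1)}$. This defines $[M_p,f_p]\in\Omega_{2n}(B_G,\nu_G)$.

The universal covering of $BP^{(2n+1)}$ is $2n$-connected. The map from $X_p$ to this covering therefore extends, non-equivariantly, over the $(2n+1)$-manifold $D(\xi_p)$. It follows that the framing of $X_p$ extends over $D(\xi_p)$, as does $z_1$.

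Now $\wM_p=G\times_PX_p$ consists of $[G:P]$ translates of $X_p$. Translation preserves $z_1$ and $z_2$, and changes the framing only by a constant unitary matrix. So $[M_p,f_p]$ satisfies (2), and the number in (1) equals $\pm[G:P_p]$. The indices $[G:P_p]$ have greatest common divisor $1$, so an integer combination of the $[M_p,f_p]$ satisfies both conditions.
\end{proof}

\section{The finiteness obstruction and the torsion}

Let $D=C(\theta_1)\otimes C(\theta_2)$, which is perfect over $\ZG$. Write $\QG=\bQ\times\cA$, where the first factor corresponds to the trivial representation. Since $G$ acts trivially on $H_*(D)$, the complex $\cA\otimes_{\ZG}D$ is acyclic. The goal of this section is the following result.

\begin{proposition}\label{torsion}
$D$ is equivalent to a finite complex $D'$ of based free $\ZG$-modules, such that $\cA\otimes_{\ZG}D'$ has trivial torsion in $K_1(\cA)/\{\pm1\}$.
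\end{proposition}

\subsection{Relative Euler characteristics}
Let $\Lambda$ be $\ZG$ or $\Zp G$. The relative group $K_0(\Lambda,\QG)$ is the Grothendieck group of perfect $\Lambda$-complexes with finite homology. There is an exact sequence
$$K_1(\Lambda)\to K_1(\QG)\xrightarrow{\partial}K_0(\Lambda,\QG)\to K_0(\Lambda),$$
and $K_0(\ZG,\QG)=\bigoplus_pK_0(\Zp G,\QG)$, the sum being over all primes (see \cite[\S40]{cr}).

Let $C$ and $C'$ be perfect over $\Lambda$, and let $h\colon C\otimes\bQ\to C'\otimes\bQ$ be an equivalence. We call $h$ a \emph{rational equivalence} from $C$ to $C'$. Some positive multiple $kh$ is induced by a morphism $g\colon C\to C'$, and the class
$$\delta(h)=[\Cone(g)]-[\Cone(k\cdot 1_C)]\in K_0(\Lambda,\QG)$$
is independent of the choices. We use the following standard properties.
\begin{itemize}
\item $\delta$ is additive under composition, vanishes on equivalences over $\Lambda$, and changes sign under a shift of degree.
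\item If $h$ is a chain map preserving finite filtrations with perfect subquotients, and induces rational equivalences $h_j$ on these, then $\delta(h)=\sum\delta(h_j)$.
\item The image of $\delta(h)$ in $K_0(\Lambda)$ is $[C']-[C]$. For finite based free complexes, $\delta(h)$ is the image of the torsion $\tau(h)$ under $\partial$.
\end{itemize}

\subsection{The proof of Proposition \ref{torsion}}
Let $S=\bZ\oplus\bZ[n]$, with trivial action and zero differential. Let $F$ be the based free complex with $F_j=\ZG$ for $0\leq j\leq n$, in which $F_j\to F_{j-1}$ is multiplication by $|G|-\sum_{g\in G}g$ for $j$ odd, and by $\sum_{g\in G}g$ for $j$ even. Since $n$ is odd, the rational homology of $F$ is $\bQ$ in degrees $0$ and $n$, and zero otherwise. As $\QG$ is semisimple, we can choose rational chain equivalences $h_1$ from $S$ to $C(\theta_1)$, and $h_2$ from $F$ to $C(\theta_2)$. Then $h=h_1\otimes h_2$ is a rational equivalence from $S\otimes F$ to $D$.

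\begin{lemma}\label{cancel}
$\delta(h)=0$ in $K_0(\ZG,\QG)$.
\end{lemma}

\begin{proof}
We localize at a prime $p$. Let $V=V_p$ if $p$ divides $|G|$, and let $V$ be the trivial representation of dimension $m$ otherwise. Let $L$ be the cellular chain complex of a finite $G$-CW structure on $S(V)$. Its $k$-invariant is the Euler class $c_m(V)$, up to sign, so $L\simeq C(\theta_1)$ over $\Zp G$. We may therefore replace $C(\theta_1)$ by $L$, and factor $h$ as a composite of rational equivalences
$$S\otimes F\xrightarrow{\ h_1\otimes 1\ }L\otimes F\xrightarrow{\ 1\otimes h_2\ }L\otimes C(\theta_2).$$

Filter the first map by the degree in $F$. On the subquotients we get the shifts by $0,1,\dots,n$ of a single rational equivalence from $S\otimes\ZG$ to $L\otimes\ZG$. Both are finite free complexes. Since $n+1$ is even, $\delta(h_1\otimes 1)=0$.

Filter the second map by the degree in $L$. We check that the subquotients $L_j\otimes C(\theta_2)$ are perfect over $\Zp G$. Each is a sum of complexes $\Ind_H^G\Res^G_HC(\theta_2)$, where $H$ is an isotropy group of $S(V)$. If $E\subseteq H$ is an elementary abelian $p$-group, then $V^E\neq 0$, and so $\theta_1^E=0$. Since $\theta_1,\theta_2$ is a system of parameters, $\theta_2^E$ has no non-trivial zero. Lemma \ref{variety} shows that $C(\theta_2)$ is perfect over $\Zp H$, as required. Hence
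$$\delta(1\otimes h_2)=\delta(1_{L_{\rm even}}\otimes h_2)-\delta(1_{L_{\rm odd}}\otimes h_2),$$
where the modules $L_{\rm even}$ and $L_{\rm odd}$ are placed in degree zero.

The fixed set in $S(V)$ of any subgroup is empty or an odd-dimensional sphere, so it has Euler characteristic zero. The $G$-sets of even-dimensional cells and of odd-dimensional cells thus have the same number of fixed points for every subgroup, and are isomorphic. So $L_{\rm even}\cong L_{\rm odd}$, and $\delta(1\otimes h_2)=0$.
\end{proof}

By Lemma \ref{cancel}, $[D]=[S\otimes F]=0$ in $K_0(\ZG)$. So $D$ is equivalent to a finite based free complex $D'$. By the lemma again, $\tau(h)$ lies in the image of $K_1(\ZG)$. After stabilizing $D'$ and changing a basis, we may assume that $\tau(h)$ is trivial. Over $\cA$, the complex $D'$ then has the same torsion as $S\otimes F=F\oplus F[n]$. This is trivial because $n$ is odd, and Proposition \ref{torsion} is proved. \qed

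\section{Surgery on the bordism element}\label{sec:surgery}

\emph{In the three lemmas of this section we assume that $n\neq 1,3,7$.}

\smallskip
Let $(M,f)$ represent the element of Proposition \ref{element}. By surgery below the middle dimension \cite[Corollary 1]{kreck}, we may take $f$ to be an $n$-equivalence. Then $\pi_1(M)=G$ and $\wM$ is $(n-1)$-connected. Since $\pi_{n+1}(B_G)=0$, we have
$$K:=\pi_{n+1}(f)=\ker\big((z_1,z_2)\colon H_n(\wM)\to\bZ\oplus\bZ\big).$$
Let $v_1,v_2\in H_n(\wM)$ be the Poincar\'e duals of $z_1,z_2$. They are $G$-invariant, and $v_1\cdot v_2=\pm1$. They span a hyperbolic plane $\bH(\bZ)$ for the intersection form, and
$$H_n(\wM)=\bH(\bZ)\perp K.$$
Elements of $K$ determine regular homotopy classes of framed immersed $n$-spheres in $M$. Their intersections and self-intersections give a skew-hermitian quadratic form $(K,\lambda,\mu)$ over $\ZG$ \cite[Theorems 1.1 and 5.2]{wallbook}. It is non-singular because of the orthogonal splitting. Surgery on a trivial $(n-1)$-sphere adds a hyperbolic plane $\bH(\ZG)$ to this form.

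Recall that the weakly simple surgery group $L'_{2n}(\ZG)$ is defined using forms on based free modules, whose adjoints have torsion in the subgroup $SK_1(\ZG)\subseteq\wh(G)$. This subgroup is finite, and it is the whole torsion subgroup of $\wh(G)$ \cite{wallnorms}.

\begin{lemma}\label{based}
After trivial surgeries, $K$ is free and has a basis for which $(K,\lambda,\mu)$ represents an element of $L'_{2n}(\ZG)$.
\end{lemma}

\begin{proof}
By Proposition \ref{element}(1), the map $\psi\colon C_*(\wM)\to D$ of Lemma \ref{compare} is an isomorphism on $H_0$ and $H_{2n}$. On $H_n$ it is surjective, with kernel $K$. So there is an exact triangle
$$K[n]\xrightarrow{\ \iota\ }C_*(\wM)\to D.$$
Thus the $\ZG$-lattice $K$ has finite projective dimension, and is therefore projective. By Proposition \ref{torsion} it is stably free. Give $C_*(\wM)$ the bases from a triangulation of $M$. After enough trivial surgeries, $K$ is free and has a basis for which the equivalence $\Cone(\iota)\simeq D'$ is simple. By Proposition \ref{torsion}, $\iota$ then becomes an equivalence over $\cA$, with trivial torsion in $K_1(\cA)/\{\pm G\}$.

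Up to sign, the adjoint of $\lambda$ is the composite
$$K[n]\xrightarrow{\ \iota\ }C_*(\wM)\simeq C^{2n-*}(\wM)\xrightarrow{\ \iota^*\ }K^*[n].$$
Poincar\'e duality for a closed manifold is simple \cite[Theorem 2.1]{wallbook}. So the torsion $\tau\in K_1(\ZG)$ of the adjoint maps into the image of $\pm G$ in $K_1(\cA)$. Its image in $K_1(\bQ)$ comes from $K_1(\bZ)=\{\pm1\}$. Hence $\tau$ has finite order in $K_1(\QG)$. The kernel $SK_1(\ZG)$ of $K_1(\ZG)\to K_1(\QG)$ is finite, so $\tau$ has finite order in $\wh(G)$, as required.
\end{proof}

\begin{lemma}\label{vanish}
The element $[K,\lambda,\mu]\in L'_{2n}(\ZG)$ is zero.
\end{lemma}

\begin{proof}
We use the computation of Bak and Wall \cite[Corollary 2.4.3]{wallVI}. For $|G|$ and $n$ odd, it says that the kernel of the multisignature on $L'_{2n}(\ZG)$ is the summand $L_{2n}(\bZ)=\cy2$. Forgetting the $G$-action multiplies this summand by the odd number $|G|$. It therefore suffices to show that the multisignature vanishes, and that the underlying quadratic form over $\bZ$ has Arf invariant zero.

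The summand $\bH(\bZ)$ has zero multisignature, so the multisignature of $K$ is the $G$-signature of $\wM$. This vanishes at each $g\neq 1$ because the action is free and $\wM$ is closed \cite[13B]{wallbook}. It vanishes at $g=1$ because $2n\equiv2\pmod 4$.

The underlying quadratic form of $K$ is the restriction of the Kervaire form $\varphi\colon H_n(\wM)\to\cy2$ of the framed manifold $\wM$. By Proposition \ref{element}(2), $\wM$ bounds a framed manifold $Y$ over which $z_1$ extends. For a framed boundary, $\varphi$ has Arf invariant zero and vanishes on the kernel of $H_n(\wM)\to H_n(Y)$ (see \cite{browder}). This kernel contains $v_1$, since $z_1$ extends. So the Arf invariant $\varphi(v_1)\varphi(v_2)$ of $\bH(\bZ)$ is zero, and hence so is that of $K$.
\end{proof}

\begin{lemma}\label{standard}
The bordism class of $(M,f)$ has a representative with fundamental group $G$ whose universal covering is diffeomorphic to $S^n\times S^n$.
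\end{lemma}

\begin{proof}
By Lemma \ref{vanish}, after more trivial surgeries $K$ is a sum of hyperbolic planes $\bH(\ZG)$. Represent a basis of a lagrangian by disjoint framed embedded spheres, and do surgery on them, as in \cite[\S5]{wallbook}. We obtain a representative $(M',f')$ of the same bordism class, with $\pi_1(M')=G$, with $\wM'$ being $(n-1)$-connected, and with $H_n(\wM')\cong\bZ\oplus\bZ$.

By \cite[Theorem D]{kreck}, for odd $n\geq 3$, two closed simply connected $2n$-manifolds are diffeomorphic if they have the same Euler characteristic and the same normal $(n-1)$-type, and admit bordant normal $(n-1)$-smoothings. Both $\wM'$ and $S^n\times S^n$ are $(n-1)$-connected framed boundaries of Euler characteristic zero. For both, the normal $(n-1)$-type is the $n$-connected cover of $BO$, and the framing gives a null-bordant normal $(n-1)$-smoothing. So they are diffeomorphic.
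\end{proof}

\begin{proof}[The proof of Theorem A]
By Propositions \ref{necessary} and \ref{lower}, only (4) $\Rightarrow$ (1) remains.

Suppose first that $d(G)=1$. Each Sylow subgroup $P$ is then abelian. The group $N_G(P)/C_G(P)$ has order prime to $|P|$, so it acts faithfully on $\Omega_1(P)$, and is therefore trivial. By Burnside's transfer theorem $G$ is nilpotent, and hence abelian. So $G$ is a product of two cyclic groups, and has a free linear action on $S^n\times S^n$ for every odd $n$.

If $d(G)>1$, then $n+1$ has an odd prime factor, so $n\neq1,3,7$. The covering transformations in Lemma \ref{standard} give the required action.
\end{proof}

\begin{proof}[The proof of Theorem B]
For a $p$-group $P$ of rank at most two, each $N_P(E)/C_P(E)$ has order $1$ or $p$, and order $p$ occurs only if $P$ is non-abelian. So $d(P)=a(P)$. The groups $P(k)$ and $B(k,\epsilon)$ are non-abelian, and contain the abelian subgroup $\la b,c\ra$ of index $p$. Part (1) now follows from Theorem A and Blackburn's classification.

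Let $G\subset\Gtwo$ have odd order. Its non-trivial irreducible real representations have even dimension, so it fixes a unit vector in the standard representation $\bR^7$. Thus $G$ is conjugate to a subgroup of $SU(3)$. An elementary abelian subgroup $E$ is diagonalizable, so it has rank at most two. The group $N_G(E)/C_G(E)$ permutes the weights of $E$ on $\bC^3$ faithfully, so it has order $1$ or $3$. Each Sylow subgroup is monomial, and so has an abelian subgroup of index $1$ or $3$. Therefore $d(G)$ divides $3$, and Theorem A gives part (2).
\end{proof}

\section{The proof of Theorem C}

The group $\wG_p$ is a central extension
$$1\to S^1\to\wG_p\to Q\to1,\qquad Q=\cy p\times\cy p,$$
and it has a representation $\Psi$ of dimension $p$ on which $S^1$ acts by scalar multiplication. For each of the $p+1$ lines $L\subset Q$, choose a character $\Phi_L$ of $Q$ with kernel $L$. By symmetry we may assume that $r\leq s$. Put
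$$V=\Psi^{\oplus r},\qquad W=\bigoplus_L\Phi_L^{\oplus s},$$
so that $\dim V=pr$ and $\dim W=ps+s$.

The circle acts freely on $S(V)$, so each isotropy group embeds in $Q$. Lifts of two independent elements of $Q$ do not commute. Hence every isotropy group has order $1$ or $p$.

Let $C$ have order $p$, with $V^C\neq0$, and let $L$ be its image in $Q$. Then $W^C=\Phi_L^{\oplus s}$ has dimension $s$. Since $[N_{\wG_p}(C),C]\subseteq C\cap S^1=1$, the normalizer of $C$ equals its centralizer $C\times S^1$, and this acts trivially on $W^C$. So $(V,W)$ is admissible of type $(pr,ps)$. Theorem \ref{model} now gives a free smooth action of $\wG_p$ on $S^{2pr-1}\times S^{2ps-1}$. \qed

\end{document}
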